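\documentclass[10pt]{article}
\usepackage{amsmath}
\usepackage{amsfonts}
\usepackage{amssymb}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\CPb}{\overline{\mathbb{CP}}{}^2}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\inter}{\operatorname{int}}
\newcommand{\state}[2]{\par\medskip\noindent{\bf #1} {\it #2}\par\medskip}
\newcommand{\pf}{\noindent{\it Proof.} }
\newcommand{\done}{\hfill$\square$\par\medskip}
\begin{document}
\vspace*{2.5cm}
{\Large\bf Exotic Spacetime:\par
Smoothness Without Gauge Fixing\par}\bigskip\bigskip

\vspace*{0.5cm}
\hspace*{1.5cm}\begin{minipage}[t]{9.5cm}
\footnotesize

\hrulefill

General covariance identifies spacetime models that differ by a
diffeomorphism. On the topological space $\R^4$ a continuum of
smoothness structures survives this identification, and it has been
announced that real numbers cannot classify them in a Borel way. Here
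we prove a strictly stronger lower bound. We attach an exotic $\R^4$,
open in Minkowski space, to every nonempty countable subset of a Cantor
set, so that two are diffeomorphic exactly when the subsets are equal.
The same holds on the topology of every globally hyperbolic
four-dimensional spacetime. It follows that every Borel gauge condition
leaves uncountably many copies of some smoothness structure. Finally,
no Borel rule can equip exotic $\R^4$'s with a preferred metric of any
signature, even if countably many candidates are allowed for each.

\hrulefill
\end{minipage}

\vspace*{1cm}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\section{\large\bf Introduction}
A gauge symmetry is usually dealt with in one of three ways. One lists
enough invariants to separate the orbits. Or one imposes a gauge
condition and tolerates a discrete set of residual copies. Or one finds
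a preferred geometry and classifies that instead, as when a Riemann
surface is traded for its metric of constant curvature. In his
comparison of spacetime with the ether, Brans \cite{Brans} stressed that
the diffeomorphism gauge has more than one orbit already at the level of
smoothness: infinitely many inequivalent smooth manifolds have the
topology of $\R^4$. This paper shows that all three methods fail for
these orbits.\par
The count itself has long been settled. Gompf \cite{G85} found an
infinite family, Taubes \cite{Taubes} a continuum, and De Michelis and
Freedman \cite{DF} a continuum inside standard $\R^4$. Gompf
\cite{G93,G17} carried these results to many other open manifolds.
Products of a three-manifold with a line were treated by Bi\v zaca and
Etnyre \cite{BE} and recently by Eli, Hom and Lidman \cite{EHL}.\par
The present question is how difficult the classification is, in the
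sense of descriptive set theory. Bergfalk and Smythe record it as
Question 6 of \cite{BS}. The best lower bound that I know of has been
announced by Gompf and Panagiotopoulos \cite{GP}: smoothings of $\R^4$
have no complete Borel invariant with real values. Panagiotopoulos,
Sparling and Christodoulou \cite{PSC} had proved a theorem of the same
kind for solutions of Einstein's equations. Such results rule out the
first method but leave the other two available. Riemann surfaces, for
example, have no complete numerical invariant, yet can be classified up
to countable ambiguity \cite{HK}.\par
We prove two theorems. Theorem 1 says that {\it equality of countable
sets of real numbers}, the Friedman--Stanley jump $=^+$ of equality
\cite{FS}, is Borel reducible to diffeomorphism of exotic $\R^4$'s. It
applies equally to $\Sigma\times\R$ for every three-manifold $\Sigma$,
and to every smooth four-manifold with a product end. Theorem 2 deduces
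that the second and third methods fail as well. Gauge theory enters only
through one published theorem, recalled in Section 3. The new step is to
recover the set of summands from an infinite sum of exotic $\R^4$'s.

\section{\large\bf Spacetime Models and Their Classification}
Manifolds and embeddings are smooth unless we say otherwise, and $\cong$
means diffeomorphic, with no condition on orientation. We use the disc
theorem and the isotopy extension theorem freely \cite{Hirsch}. The
following notions are needed.
\begin{itemize}
\item{\bf Domain}. A compact codimension-zero submanifold with boundary,
possibly empty. Two manifolds $N,N'$ are {\it diffeomorphic at infinity}
if $N\setminus\inter A\cong N'\setminus\inter A'$ for some domains
$A,A'$.
\item{\bf Borel reduction}. A Borel map from the parameters of one
classification problem to those of another, under which two parameters
are equivalent exactly when their images are. Parameter spaces are
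Polish, that is, separable and completely metrizable \cite{Kechris}.
\item{\bf The relation $=^+$}. For a Cantor set $P$ and sequences
$x,y\in P^\N$, we write $x=^+y$ if
$\{x_1,x_2,\dots\}=\{y_1,y_2,\dots\}$.
\item{\bf Admissible model}. A connected four-manifold $M$ without
boundary, with a domain $C_0$ and a component $U$ of $M\setminus C_0$ of
noncompact closure, subject to one condition. There must be an oriented
covering space $\tilde U$ of $U$ in which every relatively compact open
set embeds, preserving orientation, in
$$X_n=S^4\,\#\,n\CPb\eqno{(1)}$$
for some $n\ge0$.
\end{itemize}
Conditions of the last kind come from Gompf \cite[Section 7]{G17}.
Certainly $\R^4$ is admissible, with $C_0$ empty and $n=0$.\par
So is $\Sigma\times\R$, for any connected three-manifold $\Sigma$
without boundary. To see this, let $A$ be a connected domain in the
universal cover $\tilde\Sigma$. Since $\pi_1(A)$ is finitely generated,
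it maps trivially to $\pi_1(A')$ for some larger connected domain $A'$.
Thus $A$ embeds in the universal cover of a closed orientable
three-manifold, namely the double of $A'$, or $A'$ itself if it is
closed. By geometrization \cite{MT}, that cover is a connected sum,
along a tree, of copies of $S^3$, $S^2\times\R$ and $\R^3$. Hence $A$
embeds in $S^3$, and $A\times\R$ embeds in $S^4$.\par
This includes every globally hyperbolic spacetime. Taking for $U$ a
collar, we see that every connected four-manifold with a smooth product
end is also admissible. Examples are the interior of a compact manifold
with nonempty boundary, and any spacetime with one event removed. In all
of these cases $n=0$ suffices.

\section{\large\bf The Classical Exotic Family}
Let $B_t$ be the open ball of radius $t$ about the origin of $\R^4$.
Given a homeomorphism $h$ from $\R^4$ to a smooth manifold $R$, write
$R_t=h(B_t)$, with the smoothness inherited from $R$.

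\state{Theorem (De Michelis, Freedman; Gompf).}{There are an open set
$R\subset S^4$, a homeomorphism $h:\R^4\to R$ which is a local
diffeomorphism near the nonnegative first coordinate axis, and a
connected domain $K\subset R_{1/2}$ with the following property. For
$1\le s<t$ and $n\ge0$, no embedding
$$R_t\longrightarrow R_s\,\#\,n\CPb\eqno{\rm(2)}$$
restricts to the identity on $K$. The connected sums are formed away
from $K$.}

The argument is that of \cite{DF}, extended in \cite{G93}. For this
choice of $R$, $h$ and $K$, see \cite[Section 3]{G18}; we have enlarged
$K$ and rescaled $h$. The statement about embeddings is in the proof of
\cite[Lemma 7.3]{G17}, where it is shown that $R_s$ cannot embed in
$R_s\#n\CPb$ fixing $K$ and with image of compact closure.\par
We first put the family in a form suited to attaching many copies. Let
$\xi_1,\dots,\xi_4$ be coordinates on $\R^4$, and let
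$H=\{\xi_4\ge0\}$.

\state{Lemma 1.}{There is a smooth closed four-ball $b\subset S^4$
containing $R_2$, and an orientation-preserving embedding of $b$ in
$H\cap\{|\xi|<1\}$, by which we regard $b$ as a subset of $H$. There are
increasing sets $Q_t$, $1\le t\le2$, open in $H$, with
$R_t\subset Q_t\subset b$ and with $D=Q_t\cap\partial H$ independent of
$t$, such that:\par
{\rm(a)} $Q_t=\bigcup_{s<t}Q_s$ for $t>1$;\par
{\rm(b)} $Q_t$ is homeomorphic to $D\times[0,1)$ by a map sending
$p\in D$ to $(p,0)$;\par
{\rm(c)} for every orientation-preserving embedding $\iota:b\to X_n$,
the manifold $(X_n\setminus\iota(b))\cup\iota(Q_t)$ embeds in
$R_t\#n\CPb$ by a map equal to $\iota^{-1}$ on $\iota(K)$.}

\pf Use $h$ to give $R$ topological coordinates $(w,z)\in\R\times\R^3$.
They are smooth on an open set $O$ containing the cylinder
$T=\{0\le w\le4,\ |z|\le2\epsilon\}$, for some $0<\epsilon<1/4$. Let
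$\beta\subset T$ be the closed round ball of radius $2\epsilon$ about
$(3,0)$, and set
$$Z=\{0<w<3,\ |z|<\epsilon\},\qquad
E_t=R_t\cup Z\cup\inter\beta.\eqno{(3)}$$
By the disc theorem $b=S^4\setminus\inter\beta$ is a smooth ball. Put
$Q_t=E_t\cap b$. This is open in $b$ and meets $\partial b$ in the round
cap $D=Z\cap\partial\beta$. Embed $b$ in $H\cap\{|\xi|<1\}$ as a smooth
convex body with a flat face in $\partial H$, so that $\overline D$ lies
in the interior of that face. Then $Q_t$ is open in $H$, and (a) is
clear.\par
For (b), write $R_t\cup Z=\{-t<w<3,\ |z|<\rho(w)\}$, where $\rho$ is
continuous, positive, and equal to $\epsilon$ for $w\ge2$. Multiplying
$z$ by $\epsilon/\rho(w)$ fixes $D$ and carries $Q_t$ onto
$$\{|z|<\epsilon,\ -t<w\le3-\sqrt{4\epsilon^2-|z|^2}\},$$
which is a product of $D$ with a half-open interval.\par
For (c), the disc theorem lets us assume that $\iota$ is the inclusion
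and that the sums in (1) are formed inside $\beta$. The manifold in
question is then $E_t\#n\CPb$, so it suffices to embed $E_t$ in $R_t$
fixing $K$. Choose a smooth $\chi\ge0$, compactly supported in
$O\cap\{w>1/2\}$ and positive on $T\cap\{w\ge3/4\}$. The vector field
$-\chi\,\partial_w$ is smooth on $R$. Its forward flow fixes $K$, maps
$R_t$ into itself, and after a finite time carries $T$ into
$T\cap\{w<3/4\}\subset R_1$.\done

\section{\large\bf General Covariance: Permuting the Cells}
Fix an admissible model $M$. Choose a ray in $U$ that is properly
embedded in $M$. A closed tubular neighborhood of it identifies the
half-space $G=\{\xi_4\ge-3\}$ with a subset of $U$ that is closed in
$M$. After a reflection of $\xi_1$ if necessary, some lift of $G$ to
$\tilde U$ preserves orientation.\par
We remove $H\subset G$ from $M$ and put back a row of cells. Let
$a_i=(10i,0,0,0)$. For a finite or infinite sequence
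${\bf t}=(t_1,t_2,\dots)$ in the interval $(1,2)$, set
$$M({\bf t})=(M\setminus H)\cup\bigcup_i\,(Q_{t_i}+a_i).\eqno{(4)}$$
This open subset of $M$ is a concrete version of Gompf's end sum
\cite{G85}. We write ${\bf t}|m$ for the first $m$ terms of ${\bf t}$.
A compact set meets only finitely many cells, so Lemma 1(a) gives the
following stability property:
$$\mbox{a compact subset of $M({\bf t})$ lies in $M({\bf t}')$ for all
${\bf t}'$ near ${\bf t}$,}\eqno{(5)}$$
where nearness refers to the product topology.

\state{Lemma 2.}{{\rm(a)} $M\setminus H$ is diffeomorphic to $M$, and
$M({\bf t})$ is homeomorphic to $M$.\par
{\rm(b)} If two infinite sequences ${\bf t},{\bf t}'$ differ by a
permutation, a diffeomorphism of $M$ carries $M({\bf t})$ onto
$M({\bf t}')$.\par
{\rm(c)} If $m\le l$ and $A\subset M({\bf t}|m)$ is compact, a
diffeomorphism of $M$ fixing $A$ pointwise carries $M({\bf t}|l)$ into
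$M({\bf t}|m)$.}

\pf (a) For the first claim, stretch $\xi_4$ from $[-3,0)$ to
$[-3,\infty)$, keeping it fixed near $-3$. For the second,
$W=(M\setminus H)\cup\bigcup_i(D+a_i)$ is a manifold with boundary. By
Lemma 1(b), $M({\bf t})$ is $W$ with an external collar
$\partial W\times[0,1)$ attached. It is therefore homeomorphic to
$\inter W=M\setminus H$.\par
(b) In $\partial H=\R^3$ let $\Delta_i$ be the closed unit ball about
$a_i$, and let $\Delta_i'=\Delta_i+(0,10,0)$. Given a permutation $\pi$,
choose inductively disjoint arcs $\alpha_i$ from $\Delta_i$ to
$\Delta'_{\pi(i)}$, meeting the balls only at their endpoints and lying
in $\{\xi_1>10\min(i,\pi(i))-2\}$. Since $\min(i,\pi(i))\to\infty$, the
compact sets $\Delta_i\cup\alpha_i\cup\Delta'_{\pi(i)}$ have disjoint
connected neighborhoods forming a locally finite family. Apply the disc
theorem in each neighborhood. This gives a diffeomorphism $\theta_\pi$
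of $\R^3$, smoothly isotopic to the identity, which translates each
$\Delta_i$ onto $\Delta'_{\pi(i)}$.\par
Now $\theta=\theta_{\rm id}^{-1}\theta_\pi$ translates $\Delta_i$ onto
$\Delta_{\pi(i)}$. On the slices $\xi_4={\rm const}$ of $G$, apply the
identity for $\xi_4\le-2$, apply $\theta$ for $\xi_4\ge-1$, and use an
isotopy in between. As $G$ is closed in $M$, this extends by the
identity to a diffeomorphism of $M$. It preserves $H$ and moves the cell
at $a_i$ to $a_{\pi(i)}$.\par
(c) For $m<i\le l$, the closed half-balls $H\cap\{|\xi-a_i|\le1\}$ miss
$M({\bf t}|m)$. Choose a smooth $\chi\ge0$, positive on them, with
compact support in $\inter G$ missing $A$ and the first $m$ cells. The
forward flow of $-\chi\,\partial/\partial\xi_4$ maps $M\setminus H$ into
itself. After a finite time it has pushed the half-balls into
$M\setminus H$.\done

Part (b) is in the spirit of Einstein's hole argument: the positions of
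the cells are pure gauge. We must now find what is left when they are
forgotten.

\section{\large\bf Absolute Spacetime: A Spectrum of Sizes}
For a four-manifold $N$ and an embedding $j:K\to N$, of either
orientation, define the {\it size}
$$\sigma(j,N)=\sup\{t\in(1,2): j\mbox{ extends to an embedding }
R_t\to N\},\eqno{(6)}$$
with $\sup\emptyset=0$. The {\it spectrum} of $N$ is
$$\Spec N=\{\sigma(j,N\setminus C): C\subset N\mbox{ a domain},\
j:K\to N\setminus C\}.\eqno{(7)}$$
It is a diffeomorphism invariant. First we check that each cell
contributes its own parameter.

\state{Lemma 3.}{Let $j_i$ be the translation of $K$ onto $K+a_i$. If a
domain $C\subset M({\bf t})$ contains $C_0$ and misses the $i$th cell,
then $\sigma(j_i,M({\bf t})\setminus C)=t_i$.}

\pf The size is at least $t_i$ because $R_{t_i}\subset Q_{t_i}$. Suppose
that $j_i$ extends to an embedding $f:R_u\to M({\bf t})\setminus C$ with
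$u>t_i$. Its image is connected, misses $C_0$ and meets $U$, so it lies
in $U$. Let $\iota:b\to\tilde U$ be an orientation-preserving lift of
the translation $b\to b+a_i$. Since $R_u$ is simply connected and $K$ is
connected, $f$ has a lift $\tilde f:R_u\to\tilde U$ equal to $\iota$ on
$K$. The lift is again an embedding. Because $M({\bf t})$ meets $b+a_i$
only in the $i$th cell,
$$\tilde f(R_u)\cap\iota(b)\subset\iota(Q_{t_i}).\eqno{(8)}$$
Choose $t_i<v<u$. The set $\tilde f(\overline{R_v})\cup\iota(b)$ is
compact, so a neighborhood of it embeds in some $X_n$, preserving
orientation. By (8) and Lemma 1(c), $R_v$ then embeds in
$R_{t_i}\#n\CPb$ by a map that is the identity on $K$. This is an
embedding of the forbidden type (2).\done

The difficulty is that $K$ has many other embeddings, which may run
through several cells, and we cannot compute their sizes. The next lemma
makes the computation unnecessary.

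\state{Lemma 4.}{There are Borel functions $f_{m,k}:(1,2)^m\to[0,2]$,
for $m\ge0$ and $k\ge1$, such that for every ${\bf t}$ each element of
$\Spec M({\bf t})$ has the form $f_{m,k}(t_1,\dots,t_m)$.}

\pf Take a pair $(C,j)$ as in (7). The compact set $A=C\cup j(K)$ lies
in some $M({\bf t}|m)$. We claim that
$$\sigma(j,M({\bf t})\setminus C)=
\sigma(j,M({\bf t}|m)\setminus C).\eqno{(9)}$$
The inequality $\ge$ is clear. Conversely, suppose $j$ extends to an
embedding of $R_u$ in $M({\bf t})\setminus C$, and let $1<v<u$. The
image of $R_v$ has compact closure, so it lies in some $M({\bf t}|l)$.
Lemma 2(c) moves it into $M({\bf t}|m)$ by a diffeomorphism fixing $A$.
The new embedding still extends $j$ and still misses $C$. Letting
$v\to u$ proves (9).\par
There are only countably many compact four-manifolds with boundary, up
to diffeomorphism. For each of them choose a countable $C^\infty$-dense
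set of embeddings into $M$ of its disjoint union with $K$. This yields a
list of pairs $(C^k,j^k)$, independent of ${\bf t}$. For
${\bf s}\in(1,2)^m$ put
$$f_{m,k}({\bf s})=\sigma(j^k,M({\bf s})\setminus C^k)\eqno{(10)}$$
if $C^k\cup j^k(K)\subset M({\bf s})$, and put $f_{m,k}({\bf s})=0$
otherwise. Sufficiently close embeddings of a compact manifold are
ambiently isotopic. Hence a diffeomorphism of $M({\bf t}|m)$ carries
$(C,j)$ to some $(C^k,j^k)$, and the number in (9) is
$f_{m,k}({\bf t}|m)$.\par
Finally, suppose $f_{m,k}({\bf s})>c\ge0$. Then for some $v>c$ in
$(1,2)$ the map $j^k$ extends to an embedding of $R_v$ whose image has
compact closure in $M({\bf s})\setminus C^k$. By (5), $f_{m,k}\ge v$
near ${\bf s}$. Thus $f_{m,k}$ is lower semicontinuous, and so Borel.
\done

We now restrict the parameters so that the unknown sizes cannot be
mistaken for them.

\state{Lemma 5.}{There is a Cantor set $P\subset(1,2)$ such that, for
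every finite or infinite sequence ${\bf t}$ in $P$,
$$P\cap\Spec M({\bf t})=\{t_1,t_2,\dots\}.\eqno{\rm(11)}$$}

\pf Consider the countably many relations
$$s_0=f_{m,k}(s_{i_1},\dots,s_{i_m}),\qquad
1\le i_1,\dots,i_m\le l,\eqno{(12)}$$
on $(s_0,\dots,s_l)\in(1,2)^{l+1}$, where $l\ge0$ and indices may
repeat. Each defines a Borel set whose sections in the $s_0$ direction
have at most one point. It is meager by the Kuratowski--Ulam theorem
\cite[8.41]{Kechris}. The theorem of Kuratowski and Mycielski
\cite[19.1]{Kechris} says that, given countably many meager relations on
a nonempty perfect Polish space, some Cantor subset contains no tuple of
distinct points satisfying any of them. Let $P$ be such a set.\par
Lemma 3 with $C=C_0$ gives the inclusion $\supset$ in (11). Suppose
$s_0\in P\cap\Spec M({\bf t})$ is not a term of ${\bf t}$. By Lemma 4,
$s_0=f_{m,k}(t_1,\dots,t_m)$ for some $m,k$. List the distinct values
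among $t_1,\dots,t_m$ as $s_1,\dots,s_l$. Then the distinct points
$s_0,\dots,s_l$ of $P$ satisfy a relation (12), a contradiction.\done

\section{\large\bf Absolute Spacetime: Countable Sets as Smoothness}
Partition $\N$ into infinite sets $J_1,J_2,\dots$. For $x\in P^\N$ let
$M_x=M({\bf t})$, where $t_i=x_k$ for $i\in J_k$. Thus every term of $x$
labels infinitely many cells.

\state{Theorem 1.}{Let $M$ be an admissible model, for example $\R^4$ or
$\Sigma\times\R$. There are a Cantor set $P$ and open sets
$M_x\subset M$, $x\in P^\N$, each homeomorphic but not diffeomorphic to
$M$, such that $\{(x,p):p\in M_x\}$ is open in $P^\N\times M$ and the
following are equivalent:\par
{\rm(a)} $\{x_1,x_2,\dots\}=\{y_1,y_2,\dots\}$;\par
{\rm(b)} a diffeomorphism of $M$ carries $M_x$ onto $M_y$;\par
{\rm(c)} $M_x$ and $M_y$ are diffeomorphic;\par
{\rm(d)} $M_x$ and $M_y$ are diffeomorphic at infinity.}

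\pf Openness follows from (5), and the homeomorphism type from Lemma
2(a). For the empty sequence, (11) says that $P$ misses the spectrum of
$M\setminus H\cong M$. Since $P$ meets $\Spec M_x$, no $M_x$ is
diffeomorphic to $M$.\par
If (a) holds, the two sequences of labels take the same values, each
infinitely often. They differ by a permutation, and Lemma 2(b) gives
(b). Clearly (b) implies (c), and (c) implies (d).\par
Assume (d), and let
$\phi:M_x\setminus\inter A\to M_y\setminus\inter A'$ be a
diffeomorphism. Choose a domain $C\subset M_x$ containing $A\cup C_0$ in
its interior. Then $C'=A'\cup\phi(C\setminus\inter A)$ is a domain, and
$\phi$ carries $M_x\setminus C$ onto $M_y\setminus C'$. Given $k$, pick
$i\in J_k$ so that the $i$th cell misses $C$. By Lemma 3,
$$x_k=\sigma(j_i,M_x\setminus C)=
\sigma(\phi\circ j_i,M_y\setminus C')\in\Spec M_y.\eqno{(13)}$$
By (11), $x_k$ is a term of $y$. Exchanging $x$ and $y$ gives (a).\done

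Fix a countable base of relatively compact coordinate balls for $M$.
Those with closure in $M_x$ form an atlas that depends on $x$ in a Borel
way. So $x\mapsto M_x$ is a Borel reduction of $=^+$ to diffeomorphism
of smooth manifolds homeomorphic to $M$. Notice also that
$$M_x\subset M\cong M\setminus H\subset M_y.\eqno{(14)}$$
All of these models embed in one another, and they have exactly the same
compact submanifolds.

\section{\large\bf Absolute Spacetime: Choice of Gauge}
Call $\{y:M_y\cong M_x\}$ the {\it class} of $x$. By a {\it gauge
condition} we mean a Borel map $f$ from $P^\N$ to a Polish space such
that $f(x)=f(y)$ implies $M_x\cong M_y$. Its values on a class are the
residual copies of that smoothness structure. A complete invariant is a
gauge condition leaving one copy of each.\par
When $M=\R^4$, a {\it background rule} assigns to each $x$ a smooth
nondegenerate metric $g_x$ on $M_x$, so that $(x,p)\mapsto g_x(p)$ is
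Borel. We impose no signature, no field equations and no completeness.

\state{Theorem 2.}{{\rm(a)} For every gauge condition, and for a
comeager set of $x$, the class of $x$ has uncountably many residual
copies.\par
{\rm(b)} For every background rule on the exotic $\R^4$'s $M_x$, and for
a comeager set of $x$, the metrics $g_y$ with $y$ in the class of $x$
fall into uncountably many isometry types.}

Two lemmas are needed. The first is a form of the standard category
argument for $=^+$. A permutation $\pi$ acts by
$(\pi x)_k=x_{\pi(k)}$. The permutations form a Polish group under
pointwise convergence.

\state{Lemma 6.}{Let $f$ be a Borel map from $P^\N$ to a Polish space.
For a comeager set of $x$, every $\sigma$-compact set that contains all
the points $f(\pi x)$ also contains $f(y)$ for some $y$ outside the
class of $x$.}

\pf There is a dense $G_\delta$ set $\Omega$ such that $f|\Omega$ is
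continuous \cite[8.38]{Kechris}. A comeager set of $x$ has the following
three properties, the first two by the Kuratowski--Ulam theorem.
\begin{itemize}
\item[(i)] $\pi x\in\Omega$ for a comeager set of $\pi$.
\item[(ii)] For all distinct $i_1,\dots,i_m$, the set $\Omega\cap Y$ is
comeager in the slice $Y=\{y:y_1=x_{i_1},\dots,y_m=x_{i_m}\}$.
\item[(iii)] Every nonempty open subset of $P$ contains $x_i$ for
infinitely many $i$.
\end{itemize}
Suppose that compact sets $A_1,A_2,\dots$ cover the points $f(\pi x)$.
By (i) and Baire's theorem, one of the sets
$\{\pi:\pi x\in\Omega,\ f(\pi x)\in A_k\}$ is dense in a basic open set
$V=\{\pi:\pi(1)=i_1,\dots,\pi(m)=i_m\}$. By (iii), $Vx$ is dense in the
corresponding slice $Y$. As $\pi\mapsto\pi x$ is continuous,
$\Omega\cap Y\cap f^{-1}(A_k)$ is dense in $Y$. It is also closed in
$\Omega\cap Y$, so it equals $\Omega\cap Y$.\par
By (ii), this set contains a $y$ for which $y_{m+1}$ is not a term of
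$x$. By Theorem 1, $y$ is outside the class of $x$.\done

The second lemma shows that a geometry, once a single frame is chosen,
can be recorded by a sequence of numbers. For a connected open set
$N\subset\R^4$ let $F=N\times GL(4,\R)\subset\R^{20}$ be its frame
bundle.

\state{Lemma 7.}{To every smooth nondegenerate metric $g$ on such an $N$
one can attach a continuous map $I_g:F\to[0,1]^\N$ so that:\par
{\rm(a)} $I_{g'}(\phi_*e)=I_g(e)$ for every isometry
$\phi:(N,g)\to(N',g')$;\par
{\rm(b)} if $I_g(e)=I_{g'}(e')$ for some frames $e,e'$, then
$N\cong N'$;\par
{\rm(c)} for a background rule, and a fixed frame $e_0$ at a point of
$M\setminus H$, the map $x\mapsto I_{g_x}(e_0)$ is Borel.}

\pf The solder form and the Levi-Civita connection form together give a
coframe $\omega$ on $F$, with values in
$\R^4\oplus\mathfrak{gl}(4)=\R^{20}$. Let $X_v$ be the vector field with
$\omega(X_v)=v$. Following Schmidt \cite{Schmidt}, give $F$ the
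Riemannian metric $|\omega|^2$. Write $d$ for its distance, which is
infinite between the two components of $F$, and put $\bar d=\min(d,1)$.
Let
$$r(e)=\sup\{\rho\le1:\mbox{the closed ball of radius $\rho$ about $e$
is compact}\}.\eqno{(15)}$$
This function is positive and 1-Lipschitz.\par
The locally Lipschitz field $rX_v$ is complete. Indeed, along an
integral curve the speed is at most $|v|$ and $|\dot r|\le|v|r$ almost
everywhere. As a finite time is approached the curve is therefore
Cauchy, with $r$ bounded away from zero. It stays eventually in a
compact ball, and so it extends. Let $\Phi_v$ be the time-one map, which
is jointly continuous in $v$ and the initial point. Let $\Gamma$ be the
countable set of words in the $\Phi_v$ with $v\in\mathbb{Q}^{20}$,
including the empty word, and define
$$I_g(e)=\big(r(\gamma e),\ \bar d(\gamma e,\gamma'e)\big)_
{\gamma,\gamma'\in\Gamma}.\eqno{(16)}$$
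Continuity and (a) follow from the construction.\par
For (b), we first note that $\Gamma e$ is dense in the component of $e$.
Its closure is invariant under $\Phi_v$ for every real $v$. For any
frame $e_1$, the points $\Phi_{sv}(e_1)$ run along the whole integral
curve of $X_v$, and these curves fill a neighborhood of $e_1$. So the
closure is open as well as closed.\par
Now suppose $I_g(e)=I_{g'}(e')$. Then $\gamma e\mapsto\gamma e'$ is a
well-defined bijection of dense sets, preserving $\bar d$ and $r$. A
Cauchy sequence on which $r$ is bounded away from zero converges. Hence
this map extends to a bijection $\psi$ between the two components,
preserving $\bar d$ and $r$ and commuting with every $\Phi_v$. It
preserves lengths of curves, and thus $d$, so it is smooth by the
Myers--Steenrod theorem \cite{MS}. Differentiating
$\psi\Phi_{sv}=\Phi_{sv}\psi$ at $s=0$ shows that $\psi$ preserves every
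$X_v$. The fields with $v\in\mathfrak{gl}(4)$ span the tangent spaces of
the fibers, and the fibers within a component are connected. So $\psi$
and its inverse carry fibers to fibers, and $\psi$ descends to a
diffeomorphism $N\to N'$.\par
For (c), derivatives of $g_x$ are limits of difference quotients, so
$\omega_x$ is jointly Borel in $x$ and the frame. The distance $d_x$
between rational points of $F_x$ is the infimum of the lengths of the
countably many rational polygons joining them in $F_x$. Distances
between other points are limits of these. Next,
$$r_x(e)=\min\{1,\ \sup_L d_x(e,F_x\setminus L)\},$$
where $L$ runs over the finite unions of closed rational boxes contained
in $F_x$. The distance to the open set $F_x\setminus L$ is an infimum
over rational points. By (5), all these containment conditions are open
in $x$. Thus $d_x$ and $r_x$ are jointly Borel. An integral curve of
$r_xX_v$ on $[0,1]$ is the unique continuous curve in $F_x$ satisfying
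its integral equation at rational times. As a function of $x$ and the
initial frame it has Borel graph, so it is Borel
\cite[14.12]{Kechris}. Every entry of (16) is a composite of these
maps.\done

\noindent{\it Proof of Theorem 2.} (a) Take $x$ as in Lemma 6. If $f$
had only countably many values on the class of $x$, these would form a
$\sigma$-compact set. One of them would then equal $f(y)$ for some $y$
outside the class, contrary to the definition of a gauge condition.\par
(b) Apply Lemma 6 to $f(y)=I_{g_y}(e_0)$. Suppose that only countably
many isometry types occur in the class of such an $x$. Choose a
representative $g$ of each, and let $A$ be the union of the images of
the maps $I_g$. Frame bundles are $\sigma$-compact and the $I_g$ are
continuous, so $A$ is $\sigma$-compact. By Lemma 7(a) it contains every
$f(\pi x)$. It therefore contains $f(y)$ for some $y$ outside the class
of $x$. But then Lemma 7(b) gives $M_y\cong M_x$, a contradiction.\done

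These theorems locate smoothness relative to some familiar geometric
problems. Every Borel equivalence relation with countable classes
reduces to $=^+$, since its classes can be enumerated in a Borel way
\cite[18.10]{Kechris}. By Theorem 1 it reduces to diffeomorphism of
exotic $\R^4$'s, and by Theorem 2(a) there is no reduction in the
opposite direction. Conformal equivalence of Riemann surfaces \cite{HK}
and isometry of complete hyperbolic $n$-manifolds
\cite[Theorem D]{BS} are each bireducible with such a relation. {\it
Classifying the smoothings of the single space $\R^4$ is strictly harder
than either.}

\section{\large\bf Conclusions}
A smoothness structure on $\R^4$, or on any $\Sigma\times\R$, can record
an arbitrary countable set of real numbers while recording no
enumeration of it. This is why neither a gauge condition nor a preferred
metric can remove the diffeomorphism freedom, even up to countable
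ambiguity.\par
If $M$ carries a solution of Einstein's equations, every $M_x$ inherits
one. It is unchanged outside the tube $G$, much as in Brans's localized
examples \cite{Brans94}. These solutions are extendible, so the theorems
concern the space of models and do not predict a new gravitational
effect. They also give only a lower bound on its complexity. Isomorphism
of countable structures has been announced as an upper bound
\cite{GP,IW}, and whether that bound is attained on $\R^4$ is not
decided here.

\section{\large\bf Acknowledgments}
Several ingredients are borrowed. Counting the embeddings of $K$ is the
device of De Michelis and Freedman \cite{DF}. Permuting the summands of
an infinite end sum, and passing to a covering space, are due to Gompf
\cite{G18,G17}. I make no separate claim for the bare count of
smoothings of $\Sigma\times\R$, which rests on his covering argument and
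geometrization. Lemma 5 is in the spirit of the canonization of $=^+$ by
Kanovei, Sabok and Zapletal \cite{KSZ}. Lemma 7 was suggested by the
work of Hjorth, Gao and Kechris on isometry of connected locally compact
spaces \cite{GK}. I know the work of Gompf and Panagiotopoulos only from
its announcements, and their methods may overlap with those used here.

\end{document}
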